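\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\it Proof:\ }}
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sE}{\mathsf E}
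\newcommand{\fb}{\mathfrak b}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\Ah}{A_{\rm h}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\epsilon}

\title{\sc Thermodynamic limit of Coulomb matter interacting with a quantized radiation field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Neutral matter made of Pauli electrons and dynamical nuclei is coupled to the quantized radiation field with a smooth ultraviolet cutoff. No infrared cutoff is imposed, and the charge is not assumed to be small. It is shown that the free energy per unit volume converges at every temperature and density. The limit depends neither on the shape of the container nor on the size of the box in which the photons live. This answers a question left open by Lieb and Loss. The proof rests on a dressing transformation, which trades the soft photons for a static magnetic field, and on a cluster decomposition in which the magnetic flux is closed by reflections.
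\end{abstract}

\section{Preliminaries}
\subsection{Introduction}
Thermodynamics presupposes that the free energy of a large body is proportional to its volume and independent of its shape. For electrons and nuclei with Coulomb forces alone, this was proved by Lieb and Lebowitz \cite{ll72}. Crystals and prescribed magnetic fields are treated in \cite{fef85,hls09}.

Charges also interact through the radiation field. The Hamiltonian of nonrelativistic quantum electrodynamics has the form
\[
H=\cT(A)+V+\hf ,
\]
where $\cT(A)$ is the kinetic energy in the quantized vector potential $A$, $V$ is the Coulomb energy and $\hf$ is the energy of the photons. Stability of matter is known for classical magnetic fields \cite{lls95} and for the quantized field \cite{bfg96,ffg97}.

Lieb and Loss \cite{ll05} formulated the thermodynamic problem for $H$. The matter is confined to a container, but the photons are not. They live in a much larger box, the universe, whose black-body free energy is subtracted. Lieb and Loss proved a lower bound of the right order for the remaining free energy, and left the existence of the thermodynamic limit open. As far as we know it has remained open. We prove it in this paper.

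The argument of \cite{ll72} builds a large body from small clusters. It uses two facts:
\begin{description}
\item[(1)] the product of states of disjoint clusters is a state of their union;
\item[(2)] neutral, rotation invariant clusters do not interact.
\end{description}
Both fail for $H$. All clusters share one massless field, so their states cannot simply be multiplied. Moreover, the magnetic field is not screened. A magnetized cluster sends flux through its neighbors, and their diamagnetic response may cost an energy proportional to the volume.

One step of our proof resembles the method by which Hiroshima and Sasaki \cite{hs15} proved enhanced binding. They do not compare cluster energies in the field model directly. They displace the field by a dressing transformation, which exposes a static effective interaction and leaves a remainder that is small in a scaling parameter. Two energy comparison inequalities then reduce the problem to the effective model. One discards the remainder, and the other tests it on the undisturbed field. Like them, we use a dressing transformation, here for the soft photons.

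We close with some related work. Griffiths \cite{gri68} obtained a shape independent limit for magnetic dipoles on a lattice, using time reversal and magnetic domains; see \cite{bgw98} for dipolar fluids. There the interaction is a static pair potential. The retarded force between two atoms is studied in \cite{ms09,miy20}. Our proof needs no information about that force.

\subsection{Main results}
Let $F(\Omega,K,L)$ be the free energy of $K$ nuclei of charge $Z$ and $ZK$ electrons in a container $\Omega$, when the universe is a torus of side $L$. We introduce an infrared parameter $\s>0$ and show the following.
\begin{description}
\item[(A)] Up to an error per volume that vanishes with $\s$, the photons of momentum below $\s$ can be replaced by a static magnetic field (Lemmas \ref{upper} and \ref{lower}).
\item[(B)] A nearly optimal state of any large body can be cut into cubic clusters of bounded size, with almost no loss of free energy (Proposition \ref{cut}).
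\item[(C)] Copies of these clusters can be assembled in any other large container, again with almost no loss (Proposition \ref{fill}).
\item[(D)] $F(\Omega,K,L)/|\Omega|$ converges to a convex function of the density along every van Hove sequence, uniformly in $L$ (Theorem \ref{main}).
\end{description}
Statement (D) is the main theorem.

\subsection{Strategies}
{\bf (Reduction to a static field)}
In \cite{hs15} the displacement of the field follows the particles and produces a pair potential. Here its profile is chosen variationally, and it produces a classical magnetic field together with its energy. The parameter $\s$ plays the role of the scaling parameter of \cite{hs15}. Replacing a small density of modes by numbers is familiar from the Bose gas \cite{lsy05}. The remaining photons have a positive minimal energy, so they can be divided among the clusters. Inside each cluster a second dressing, a gauge transformation, removes the large vector potential created by distant matter.

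{\bf (Closing the flux by reflections)}
Mirror images of a cubic cluster have equal normal magnetic fields on their common face. An array of mirror images therefore carries a periodic field of mean zero, which can be switched off at the cost of a surface energy. This takes the place of the domains of \cite{gri68}. Reflections are used in a similar way for classical long range problems in \cite{aco09}.

{\bf (Screening at a selected scale)}
Clusters that share their flux cannot be rotated independently, so fact (2) is not available. We show instead that the coarse-grained charge is small at most dyadic scales, and we cut at such a scale. The cutting uses the sliding method of \cite{cly88,gs95} and the localization of states and entropy of \cite{hls09}.

\medskip
The model is defined in Section 1.4. Section 2 introduces the dressing transformation and states the theorem and the two cluster estimates. These are proved in Section 3. Appendix \ref{appA} contains a local form of stability of matter, and Appendix \ref{appB} contains the comparison inequalities for the field.

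\subsection{Definition}
We use Heaviside--Lorentz units with $\hbar=c=1$. Fix $e>0$, an integer $Z\ge1$, the masses of the electron and the nucleus, and a temperature $T=1/\beta\ge0$.

Let $\Omega\subset\RR^3$ be bounded and open. We write $\cH_{N,K}(\Omega)$ for the Hilbert space of $N$ electrons (fermions of spin $1/2$) and $K$ spinless nuclei in $\Omega$. The nuclei may be bosons or fermions. Put $n=N+K$. Particle $j$ has position $x_j$, mass $m_j$ and charge $ez_j$, where $z_j\in\{-1,Z\}$. With Dirichlet boundary conditions we set
\[
\cT(A)=\sum_{j=1}^n\frac{D_j^2}{2m_j},\qquad
V=\frac{e^2}{4\pi}\sum_{i<j}\frac{z_iz_j}{|x_i-x_j|}.
\]
Here $D_j=p_j-ez_jA(x_j)$ for a nucleus and $D_j={\bf s}_j\cdot(p_j-ez_jA(x_j))$ for an electron, ${\bf s}$ being the Pauli matrices.

The universe is $\TT_L=\RR^3/L\ZZ^3$. Functions on $\TT_L$ are identified with periodic functions on $\RR^3$. With $k$ running over $(2\pi/L)\ZZ^3\setminus\{0\}$, the field is
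\begin{equation}\label{A}
A(x)=L^{-3/2}\sum_{k}\sum_{\lambda=1,2}\frac{\hat\varphi(k)}{\sqrt{2|k|}}\,\varepsilon_\lambda(k)
\big(a_\lambda(k)e^{ikx}+a^*_\lambda(k)e^{-ikx}\big),
\end{equation}
and $\hf=\dG(|k|)$. We assume throughout:
\begin{description}
\item[(UV)] $\hat\varphi\in C_0^\infty(\RR^3)$ is real and radial.
\end{description}
The unit of length is chosen so that $\hat\varphi(k)=0$ for $|k|\ge1$, and $L$ is an integer in this unit.

Let $N=ZK$, and let $H$ be the Friedrichs extension of $\cT(A)+V+\hf$. That this operator is bounded below also follows from the estimates of Section 3.1. Following \cite{ll05}, we define
\begin{equation}\label{F}
F(\Omega,K,L)=-T\log\frac{\Tr e^{-\beta H}}{\Tr e^{-\beta\hf}} .
\end{equation}
For $T=0$, $F$ is the bottom of the spectrum of $H$.

\begin{definition}{\rm
A sequence $(\Omega_i,K_i,L_i)$ is {\it admissible of density} $\nu>0$ if
\begin{description}
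\item[(VH)] $|\Omega_i|\to\infty$, and $|\{x:\dist(x,\partial\Omega_i)\le r\}|/|\Omega_i|\to0$ for every $r>0$;
\item[(DE)] $K_i/|\Omega_i|\to\nu$;
\item[(UN)] $\Omega_i\subset[-L_i/4,L_i/4]^3$.
\end{description}}
\end{definition}

We work with the Gibbs variational principle. Consider matter and finitely many oscillators with one-particle operator $h>0$. Let $\omega_h$ be the thermal state of the oscillators, which is the vacuum if $T=0$. States $\gamma$ are density matrices with finite kinetic energy and finite photon number. We put
\[
\cR_h(\gamma)=\av{\dG(h)}_\gamma-TS(\gamma)+T\log\Tr e^{-\beta\dG(h)},
\]
where $S$ is the von Neumann entropy and the last two terms are absent if $T=0$. Omitting the uncoupled modes, we have
\[
F=\inf_\gamma\{\av{\cT(A)+V}_\gamma+\cR_{|k|}(\gamma)\}.
\]
Let $\gamma_{\rm f}$ be the marginal of $\gamma$ on the oscillators, and $S({\rm m}|{\rm f})=S(\gamma)-S(\gamma_{\rm f})$. Then
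\[
\cR_h(\gamma)=\cR_h(\gamma_{\rm f})-TS({\rm m}|{\rm f}),\qquad \cR_h(\gamma_{\rm f})\ge0 .
\]
For $T>0$, $\cR_h(\gamma_{\rm f})/T$ is the entropy of $\gamma_{\rm f}$ relative to $\omega_h$.

We use strong subadditivity of entropy and the following consequence of the monotonicity of relative entropy \cite{op93}. If $P$ is the law of the oscillator coordinates $\xi$, and $\gamma_\xi$ is the state of the rest of the system given $\xi$, then
\begin{equation}\label{meas}
S(\gamma)-S(\gamma_{\rm f})\le\int S(\gamma_\xi)\,dP(\xi).
\end{equation}

Constants $C$ depend only on $e$, $Z$, the masses, $\hat\varphi$, $T$ and the densities under consideration. Any further dependence is shown by subscripts.

\section{Existence of the thermodynamic limit}
\subsection{Dressing transformation}
Let $0<\s\le1/20$ be small, depending on $T$. Fix a smooth function $\alpha$ that equals $0$ on $[0,1]$ and $\pi/2$ on $[2,\infty)$. Put $\kappa_{\rm s}=\cos\alpha(|k|/\s)$ and $\kappa_{\rm h}=\sin\alpha(|k|/\s)$.

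An oscillator that is not coupled to the matter cancels in \eqref{F}. Such oscillators may be added, deleted or given new frequencies. Add an uncoupled copy of the field, and rotate the two copies of the mode $k$ by the angle $\alpha(|k|/\s)$. Then $A$ becomes a sum of two independent fields, with form factors $\kappa_{\rm s}\hat\varphi$ and $\kappa_{\rm h}\hat\varphi$.

For the {\it soft} field we keep the modes $0<|k|\le2\s$, whose energy we call $H_{\rm s}$. This field is $g*\mathcal A$. Here $\mathcal A$ is given by \eqref{A} with these modes and with $\hat\varphi$ replaced by $1$, and $g$ is the kernel of the Fourier multiplier $\kappa_{\rm s}\hat\varphi$. We write $\mathcal B=\curl\mathcal A$. The derivatives of $g$ of order at most three satisfy
\begin{equation}\label{g}
|\partial^a g(x)|\le C\s^3(1+\s|x|)^{-20}.
\end{equation}

For the {\it hard} field we keep three components for every $k\in(2\pi/L)\ZZ^3\cap(-\pi,\pi]^3$. We give them a frequency $\tilde\omega(k)\ge\s/2$ that is smooth, $2\pi$-periodic and even in each coordinate, and equals $|k|$ for $\s\le|k|\le1$. After a discrete Fourier transformation there is a three-component oscillator $a_y$ at each $y\in\ZZ^3/L\ZZ^3$. Put $\xi_y=a_y+a_y^*$ and $\cN_y=a_y^*\cdot a_y$. The hard field is
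\[
\Ah(x)=\sum_{y\in\ZZ^3}G(x-y)\xi_y ,
\]
where $G$ is the Schwartz kernel of the multiplier $\kappa_{\rm h}\hat\varphi\,(2|k|)^{-1/2}(1-k\otimes k/|k|^2)$. Its energy is $\dG(h)$, where $h$ is convolution with the rapidly decreasing Fourier coefficients $\check\omega$ of $\tilde\omega$. Neither $G$ nor $\check\omega$ depends on $L$.

Thus $F$ is exactly the free energy of $\cT(g*\mathcal A+\Ah)+V+\dG(h)+H_{\rm s}$. Let $\sA\in H^1(\TT_L;\RR^3)$ be a classical potential with $\sB=\curl\sA$, and let $\gamma$ be a state of the matter and the hard field. The effective free energy is
\[
\cF(\sA,\gamma)=\av{\cT(g*\sA+\Ah)+V}_\gamma+\cR_h(\gamma).
\]

\begin{lemma}\label{upper}
For all $\sA$ and $\gamma$,
\[
F\le\cF(\sA,\gamma)+\frac12\int_{\TT_L}|\sB|^2+C\s n .
\]
\end{lemma}
\proof
Replace $\sA$ by its transverse part in the modes $0<|k|\le2\s$. This does not increase $\int|\sB|^2$, and it changes $g*\sA$ only by a gauge transformation on $\RR^3$. Let $\mathcal U$ be the Weyl operator with $\mathcal U^*\mathcal A\,\mathcal U=\mathcal A+\sA$ that leaves the electric field unchanged. Then
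\begin{align*}
\mathcal U^*H\mathcal U&=\cT(g*\sA+\Ah)+V+\dG(h)+\frac12\int|\sB|^2+H_{\rm s}+H_{\rm R},\\
H_{\rm R}&=(\text{terms linear in }\mathcal A)+\sum_j\frac{e^2z_j^2}{2m_j}|g*\mathcal A(x_j)|^2 .
\end{align*}
Test this on the product of $\gamma$ and the thermal state of $H_{\rm s}$. The linear terms have mean zero, and
\[
\av{|g*\mathcal A(x)|^2}\le CL^{-3}\sum_{0<|k|\le2\s}\Big(\frac{T}{|k|^2}+\frac1{|k|}\Big)\le C\s .
\]
\qed

\begin{lemma}\label{lower}
For every measurable $w:\TT_L\to[0,1]$,
\[
\inf_{\sA,\gamma}\Big\{\cF(\sA,\gamma)+\frac{1-\s}2\int w|\sB|^2\Big\}\le F+C\s^2\int w ,
\]
where the infimum may be restricted to smooth $\sA$.
\end{lemma}
\proof See Appendix \ref{appB}. \qed

\subsection{Main results}
\begin{theorem}{\bf (Thermodynamic limit)}\label{main}
Assume (UV), and let $e>0$, $Z\ge1$, the masses and $T\ge0$ be arbitrary. There is a convex continuous function $f:(0,\infty)\to\RR$ such that
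\[
\lim_{i\to\infty}\frac{F(\Omega_i,K_i,L_i)}{|\Omega_i|}=f(\nu)
\]
for every admissible sequence of density $\nu$.
\end{theorem}
Since the $L_i$ are restricted only by (UN), the convergence is uniform in the size of the universe. This gives the order of limits of \cite{ll05}.

\begin{corollary}{\bf (Infinite universe)}
If $(\Omega_i,K_i)$ satisfies (VH) and (DE), then
\[
\lim_{i\to\infty}\liminf_{L\to\infty}\frac{F(\Omega_i,K_i,L)}{|\Omega_i|}
=\lim_{i\to\infty}\limsup_{L\to\infty}\frac{F(\Omega_i,K_i,L)}{|\Omega_i|}=f(\nu).
\]
\end{corollary}

\begin{remark}{\rm
The Coulomb potential is not smeared, and the spin of the electrons is coupled to the field. We do not assume that the matter is free of spontaneous magnetization. We do use neutrality and the smoothness of $\hat\varphi$. A sharp cutoff and the removal of the cutoff are not treated.}
\end{remark}

\subsection{Cluster free energies}
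Let $0<\theta<1/10$, and let $\ell\ge1/\theta$ be a power of $2$. A {\it cell} is a cube $c$ of side $\ell$ with corners in $(\ZZ+\frac12)^3$. Let $c^\circ$ be the set of points at distance more than $\theta\ell$ from its complement. Let $h_c\ge\s/2$ be the matrix $(\check\omega(y-y'))_{y,y'\in c\cap\ZZ^3}$.

A {\it tile} $\tau$ over $c$ consists of numbers $N$ and $K$, a smooth divergence free field $\sfb$ on $c$, and a state $\gamma$ of $\cH_{N,K}(c^\circ)$ and the oscillators in $c$. It need not be neutral. We put
\[
Q=ZK-N,\qquad K^+=\max\{K,N/Z\},\qquad \sE=\int_c|\sfb|^2 .
\]

Extend $\sfb$ to a field $\sfb^\sharp$ on $\RR^3$ by repeated reflection in the faces of $c$, as a pseudovector. Each reflection keeps the normal component and reverses the tangential ones. Hence $\sfb^\sharp$ is divergence free and $2\ell$-periodic, and it has mean zero. So $\sfb^\sharp=\curl\sa$ for a unique periodic, divergence free $\sa$ of mean zero. By Fourier series,
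\begin{equation}\label{per}
\int_{c'}|\sa|^2\le C\ell^2\sE\qquad\text{for every cell }c' .
\end{equation}
The vector potential and the free energy of the tile are
\begin{align*}
A_\tau&=g*\sa+\sum_{y\in c}G(\cdot-y)\xi_y,\\
\Phi(\tau)&=\av{\cT(A_\tau)+V}_\gamma+\cR_{h_c}(\gamma)+\tfrac12\sE .
\end{align*}

Let $\eta$ be a smooth radial probability density supported in $|x|\le\theta\ell$, obtained from a fixed one by scaling. Put $\rho=\sum_jz_j\delta_{x_j}$ and $\bar\rho=\av\rho_\gamma$. The errors made in joining tiles will be measured by
\begin{align*}
\Delta(\tau)={}&\ell^2+\ell^{-1}\big(\av{\cT(A_\tau)}+\sE\big)+\ell^2\|\eta*\bar\rho\|_2^2\\
&+\sum_{y\in c}\big(\ell^{-1}+\dist(y,\partial c)^{-20}\big)\av{\cN_y}.
\end{align*}
The function $\eta*\bar\rho$ is supported in $c$ and has integral $Q$. Therefore
\begin{equation}\label{Q}
Q^2/\ell\le\ell^2\|\eta*\bar\rho\|_2^2\le\Delta(\tau).
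\end{equation}

A tile can be translated by a lattice vector or reflected in a face. A reflection acts on positions and oscillators as on vectors, and on $\sfb$ and the spins as on pseudovectors. None of $\Phi,\Delta,\sE,N,K$ changes.

A {\it mixture} is a finite family of tiles $\tau_a$ of the same side $\ell$, each with $n\le\ell^4$, together with weights $t_a\ge0$ of sum one. For a function $X$ of a tile we write $\overline X=\ell^{-3}\sum_at_aX(\tau_a)$.

The theorem will follow from the next two propositions.

\begin{proposition}{\bf (Cutting)}\label{cut}
Fix an admissible sequence of density $\nu$, the parameter $\s$, and $\delta>0$. Let $\theta$ be small enough, depending on these data. Let $\delta'>0$, let the integer $s$ be large enough, and then let $i$ be large enough. For more than half of the values $\ell\in\{2^{s+1},\dots,2^{2s}\}$ there is a mixture of side $\ell$ with
\[
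\overline\Phi\le\frac{F(\Omega_i,K_i,L_i)}{|\Omega_i|}+C\s+\delta,\qquad
|\overline{K^+}-\nu|\le\delta,\qquad\overline\sE\le C,\qquad\overline\Delta\le\delta' .
\]
\end{proposition}

\begin{proposition}{\bf (Filling)}\label{fill}
Let $J\ge3$ be a multiple of $Z$, and put $\lambda_J=(1-2/J)J^3/(J+4)^3$. Suppose that a mixture satisfies $|\overline{K^+}-\nu|\le\nu/J$. Then for every admissible sequence of density $\nu$,
\[
\limsup_{i\to\infty}\frac{F(\Omega_i,K_i,L_i)}{|\Omega_i|}
\le\lambda_J\overline\Phi+C\s+\frac{C_\s}J(1+\overline\sE)+C_{\s,\theta,J}\overline\Delta .
\]
\end{proposition}

\section{Proof of the main theorem}
\subsection{A priori bounds}
Divide $\RR^3$ into unit cubes $q$, and let $q^*$ be the concentric cube of side $6$. For a smooth potential $A$ with $B=\curl A$, and a bounded open set $\cO$, put
\[
b_q=1+\sup_{q^*}(|B|+|\nabla B|),\qquad
\fb_\cO=\sum_{q^*\cap\cO\ne\emptyset}b_q^2 .
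\]
Let $\#\cO$ be the number of terms in this sum. Let $Y$ be the Yukawa energy, obtained from $V$ by replacing $1/|x|$ with $e^{-|x|}/|x|$.

\begin{lemma}\label{stab}
Let $A$ be a smooth potential, which may depend on the oscillator coordinates. On $\cH_{N,K}(\cO)$, for all $\eps>0$ and $E\ge1$,
\begin{align}
\max\{-V,-Y\}&\le\tfrac14\cT(A)+\eps\fb_\cO+C_\eps n,\label{s1}\\
TS({\rm m}|{\rm f})&\le\tfrac12\av{\cT(A)}+\eps\av{\fb_\cO}+C_\eps n,\label{s2}\\
EN&\le C\big(\cT(A)+\fb_\cO+E^3\#\cO\big).\label{s3}
\end{align}
\end{lemma}
\proof See Appendix \ref{appA}. \qed

\begin{lemma}\label{field}
Let $0\le w\le1$ on $\TT_L$. Every state $\gamma_{\rm s}$ of the soft field satisfies
\begin{equation}\label{f1}
\frac{1-\s}2\int w\av{|\mathcal B|^2}\le\cR_{|k|}(\gamma_{\rm s})+C\s^2\int w .
\end{equation}
Every state $\gamma_{\rm f}$ of the hard field satisfies, for $|a|\le3$,
\begin{align}
\int w\av{|\partial^a\curl\Ah|^2}&\le C\Big(\cR_h(\gamma_{\rm f})+\int w\Big),\label{f2}\\
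\sum_yw(y)\av{\cN_y}&\le C_\s\Big(\cR_h(\gamma_{\rm f})+\sum_yw(y)\Big).\label{f3}
\end{align}
\end{lemma}
\proof See Appendix \ref{appB}. \qed

We also need simple trial states.
\begin{lemma}\label{trial}
Given a cube of side $\ell$ and numbers $N,K$, there is a pure state of the matter, supported in the concentric cube of side $\ell/2$, with
\[
\Big\langle\sum_jp_j^2\Big\rangle\le Cn^{5/3}\ell^{-2},\qquad
|\bar\rho|\le C|Q|\ell^{-3},\qquad \av V\le CQ^2/\ell .
\]
\end{lemma}
\proof
Take a real $\zeta\in C_0^\infty((-1,1)^3)$ with $\sum_{m\in\ZZ^3}\zeta(x+m)^2=1$. The functions $\zeta(x)e^{2\pi im\cdot x}$ are orthonormal and have the same modulus. Rescale them to the smaller cube. Let fermions occupy those with the smallest $|m|$, and put all bosons into the one with $m=0$. The first two bounds are immediate. The pair density of each species is at most the product of its one-particle densities. So $\av V$ is at most the Coulomb energy of $\bar\rho$.
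\qed

For $r\ge1/\s$ we use the weight
\[
w(x)=\min\{1,(r/\dist(x,\Omega))^{10}\},
\]
with the distance taken on $\TT_L$. We put $\hat\rho(k)=\sum_jz_je^{-ikx_j}$ and
\[
\cD=\int_{\RR^3}\frac{\av{|\hat\rho(k)|^2}}{k^2(1+k^2)}\,dk .
\]

\begin{lemma}\label{apriori}
Fix $\s$ and $r\ge1/\s$. Let $(\Omega,K,L)$ be a sufficiently late member of an admissible sequence. Then $|F|\le C|\Omega|$. There are a smooth $\sA$ and a state $\gamma$ such that, with $A=g*\sA+\Ah$,
\begin{gather}
\cF(\sA,\gamma)+\frac12\int w|\sB|^2\le F+C\s|\Omega|,\label{a1}\\
\int w|\sB|^2+\av{\cT(A)}+\av{\fb_\Omega}+\cD+\max\{0,-\av V\}\le C|\Omega|,\label{a2}\\
\sum_yw(y)\av{\cN_y}\le C_\s|\Omega|.\label{a3}
\end{gather}
\end{lemma}
\proof
The $2^jr$-neighborhood of $\Omega$ has at most $C8^j$ times the volume of its $r$-neighborhood. By (VH), therefore, $\int w+\sum_yw(y)\le C|\Omega|$.

Also by (VH), $\Omega$ contains at least $|\Omega|/2$ of the unit cubes. Distribute the particles evenly among them in neutral states from Lemma \ref{trial}. These have $\bar\rho=0$, so they have no mutual Coulomb energy. Put the full field \eqref{A} in its thermal state, in which $\av{|A(x)|^2}\le C$. This gives $F\le C|\Omega|$.

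Now let $\sA$ and $\gamma$ be arbitrary. We have $V-Y=\frac{e^2}{2(2\pi)^3}\int\frac{|\hat\rho|^2}{k^2(1+k^2)}dk-\frac{e^2}{8\pi}\sum_jz_j^2$. Hence \eqref{s1} and \eqref{s2} give
\[
\cF(\sA,\gamma)\ge\tfrac14\av{\cT(A)}+C^{-1}\cD+\cR_h(\gamma_{\rm f})-2\eps\av{\fb_\Omega}-C_\eps n .
\]
By \eqref{g} and $r\s\ge1$ we have $|\partial^ag|*w\le Cw$. The Sobolev inequality and \eqref{f2} thus yield
\[
\av{\fb_\Omega}\le C\Big(\int w|\sB|^2+\cR_h(\gamma_{\rm f})+|\Omega|\Big).
\]
Choose $\eps$ small, independently of $\s$. Then
\begin{align*}
&\cF(\sA,\gamma)+\frac{1-\s}2\int w|\sB|^2+C|\Omega|\\
&\qquad\ge C^{-1}\Big(\int w|\sB|^2+\av{\cT(A)}+\av{\fb_\Omega}+\cD+\cR_h(\gamma_{\rm f})\Big).
\end{align*}
With Lemma \ref{lower} this gives $F\ge-C|\Omega|$. Take $(\sA,\gamma)$ within $1$ of the infimum in that lemma. Then \eqref{a2} follows, using \eqref{s1} for its last term, and \eqref{a3} follows from \eqref{f3}. Finally \eqref{a1} holds because $\s\int w|\sB|^2\le C\s|\Omega|$.
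\qed

\subsection{Decoupling of cells}
Two lemmas compare a cell inside a large system with an isolated tile. Let $\cC$ be a finite family of cells that do not overlap on $\TT_L$. Let $h^\cC$ be the direct sum of the $h_c$, $c\in\cC$, and of the compression of $h$ to the remaining sites. Put
\[
d(y)=\dist\Big(y,\bigcup_{c\in\cC}\partial c\Big)^{-20},\qquad\text{so that}\quad\sum_yd(y)\le C\ell^2|\cC| .
\]

\begin{lemma}\label{decouple}
Every state satisfies
\[
|\cR_h(\gamma)-\cR_{h^\cC}(\gamma)|\le C_\s\sum_yd(y)(1+\av{\cN_y}).
\]
\end{lemma}
\proof
The matrix $h-h^\cC$ contains only terms $\check\omega(y-y')$ for which $y$ and $y'$ are separated by the boundary of a cell. Its absolute row sums are therefore at most $C_\s d(y)$. Hence $\pm(h-h^\cC)\le C_\s d$, which controls the difference of the energies.

Let $h_t\ge\s/2$ interpolate linearly between $h^\cC$ and $h$. The derivative of $T\log\Tr e^{-\beta\dG(h_t)}$ is $-\Tr[(h-h^\cC)(e^{\beta h_t}-1)^{-1}]$. Its modulus is at most $C_\s\sum_yd(y)$.
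\qed

For a cell $c$ put $\pi_c(x)=(1+\dist(x,c)/\ell)^{-20}$ and
\[
X_c=\int_{\RR^3}\pi_c|\sB|^2+\sum_{y\in\ZZ^3}\pi_c(y)|\xi_y|^2 .
\]

\begin{lemma}{\bf (Dressing of a cell)}\label{dress}
Let $A=g*\sA+\Ah$, and let $\tau$ be a tile over $c$ whose field is $\sB|_c$. There is a real function $\lambda_c$ on $c^\circ$, depending only on $\sA$, with the following property. Put $U_c=\exp(ie\sum_jz_j\lambda_c(x_j))$. Then each of the forms $U_c^*\cT(A)U_c$ and $\cT(A_\tau)$ is bounded by $1+\ell^{-1}$ times the other, plus $C_{\s,\theta}\,n\ell^{-9}X_c$.
\end{lemma}
\proof
For $x\in c^\circ$, $x'\notin c$ and any $p$, we have
\[
|g(x-x')|+|G(x-x')|\le C_{\s,\theta,p}\,\ell^{-p}\pi_c(x').
\]
The field $\sB-\sfb^\sharp$ vanishes in $c$, and $\int\pi_c|\sfb^\sharp|^2\le C\sE\le CX_c$. By the Schwarz inequality, on $c^\circ$,
\[
|g*(\sB-\sfb^\sharp)|^2+\Big|\sum_{y\notin c}G(\cdot-y)\xi_y\Big|^2\le C_{\s,\theta}\,\ell^{-12}X_c .
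\]
The set $c^\circ$ is convex. The Poincar\'e gauge gives $\lambda_c$ with
\[
|g*(\sA-\sa)-\nabla\lambda_c|\le C\ell\sup_{c^\circ}|g*(\sB-\sfb^\sharp)| .
\]
Thus $|A-\nabla\lambda_c-A_\tau|^2\le C_{\s,\theta}\ell^{-10}X_c$ on $c^\circ$. Now use $U_c^*\cT(A)U_c=\cT(A-\nabla\lambda_c)$ and $\|u+v\|^2\le(1+\ell^{-1})\|u\|^2+(1+\ell)\|v\|^2$.
\qed

\subsection{Proof of Proposition \ref{cut}}
Take $r=2^{2s+2}$. Let $\sA$, $\gamma$ and $A$ be as in Lemma \ref{apriori}, and drop the index $i$. Let $\eps>0$. In this proof $o(1)$ denotes a quantity that tends to zero as $s\to\infty$ with $\s,\theta,\eps$ fixed, provided $i$ is large enough for each $s$.

\medskip\noindent{\bf Step 1: choice of the scale.}
Put
\[
\cD_\ell=\int\frac{\ell^2}{(1+\ell^2k^2)^2}\av{|\hat\rho(k)|^2}\,dk .
\]
The sum of $\ell^2(1+\ell^2k^2)^{-2}$ over $\ell=2,4,8,\dots$ is at most $C/(k^2(1+k^2))$. By \eqref{a2}, more than half of the $s$ values of $\ell$ satisfy
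\begin{equation}\label{scale}
\cD_\ell\le C|\Omega|/s=o(1)|\Omega| .
\end{equation}
We fix such a value.

\medskip\noindent{\bf Step 2: localization.}
Choose $0\le\chi\le1$ with $\chi$ and $\sqrt{1-\chi^2}$ smooth. Let $\chi$ be supported in $[2\theta,1-2\theta]^3$ and equal to $1$ on $[3\theta,1-3\theta]^3$.

Let $u$ be uniformly distributed in $[0,\ell)^3$, and let $u'$ be the nearest point of $(\ZZ+\frac12)^3$. Let $\cC$ consist of the cells $c=u'+\ell m+[0,\ell]^3$, $m\in\ZZ^3$, that meet $\Omega$. Put
\[
\chi_c(x)=\chi\big((x-u)/\ell-m\big),\qquad \chi_0=\Big(1-\sum_c\chi_c^2\Big)^{1/2}.
\]
Then $\chi_c$ is supported in $c^\circ$, $w=1$ on every $c\in\cC$, and $\ell^3|\cC|=(1+o(1))|\Omega|$.

Apply the isometry $\psi\mapsto(\chi_0\psi,(\chi_c\psi)_c)$ to every particle. Then measure the numbers $(N_c,K_c)_{c\in\cC}$. For each outcome we obtain a state $\gamma'$ on the tensor product of three kinds of factors: the matter in $c^\circ\cap\Omega$ for each $c$, the remaining matter (labelled $0$), and the hard field.

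We write $\EE$ for the average over $u$ and the outcome. We write $\av\cdot_c$ for the expectation in $\gamma'$ of an observable of piece $c$ and the field. The averaged state of the field is still $\gamma_{\rm f}$.

The measurement does not decrease the entropy of the averaged state. A nonnegative integer variable of mean $\mu$ has entropy at most $1+\log(1+\mu)$. Together with the IMS formula, this gives
\begin{gather}
S(\gamma)\le\EE S(\gamma')+C\,\EE|\cC|\log\ell,\qquad \EE n_0\le C\theta|\Omega|,\label{l1}\\
\EE\Big(\av{\cT(A)}_0+\sum_c\av{\cT(A)}_c\Big)\le\av{\cT(A)}_\gamma+o(1)|\Omega| .\label{l2}
\end{gather}

\medskip\noindent{\bf Step 3: the Coulomb energy.}
Put $\vartheta(x)=\int\chi(x+y)^2\chi(y)^2dy$. It is even, smooth and compactly supported, and $1-C\theta\le\vartheta(0)\le1$. For any pair potential $v$,
\begin{equation}\label{slide}
\EE\sum_c\Big\langle\sum_{i\ne j}z_iz_jv(x_i-x_j)\Big\rangle_c
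=\Big\langle\sum_{i\ne j}z_iz_j\,v(x_i-x_j)\,\vartheta\Big(\frac{x_i-x_j}\ell\Big)\Big\rangle_\gamma .
\end{equation}

The function $(\vartheta(x)-\vartheta(0))/|x|$ is continuous and vanishes at $0$. Its Fourier transform is a positive multiple of
\[
\int\hat\vartheta(p)\big(|k-p|^{-2}-|k|^{-2}\big)dp .
\]
For $|k|\le1$ this is at most $C_\theta$. For $|k|\ge1$ its modulus is at most $C_\theta|k|^{-4}$. To see this, use Taylor's formula and the evenness of $\hat\vartheta$ for $|p|\le|k|/2$, and the rapid decrease of $\hat\vartheta$ elsewhere. The transform is therefore integrable and bounded above by $C_\theta(1+k^2)^{-2}$. By scaling, \eqref{slide}, \eqref{scale} and \eqref{a2},
\begin{equation}\label{l3}
\EE\sum_c\av V_c\le\vartheta(0)\av V_\gamma+C_\theta\cD_\ell\le\av V_\gamma+(C\theta+o(1))|\Omega| .
\end{equation}

Next take $v=\ell^2\,\eta*\eta$. Then $v(x)\vartheta(x/\ell)=\ell^{-1}v_1(x/\ell)$, where $v_1\in C_0^\infty$ depends only on $\theta$. The diagonal terms $i=j$ contribute at most $C_\theta n/\ell$. Hence
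\begin{equation}\label{l4}
\EE\sum_c\ell^2\av{\|\eta*\rho\|_2^2}_c\le C_\theta(\cD_\ell+n/\ell)=o(1)|\Omega| .
\end{equation}
As in \eqref{Q}, it follows that $\EE\sum_cQ_c^2\le o(1)\ell|\Omega|$. By the Schwarz inequality, $\EE\sum_c|Q_c|=o(1)|\Omega|$.

\medskip\noindent{\bf Step 4: discarded matter.}
Call a cell {\it overfull} if $n_c>\ell^4$. There are at most $n\ell^{-4}$ such cells. Apply \eqref{s3} to each of them with $E=\ell^{1/3}$, and note that $\sum_c\fb_{c^\circ\cap\Omega}\le C\fb_\Omega$. By \eqref{l2} and \eqref{a2}, the overfull cells contain $o(1)|\Omega|$ electrons on average. Since $ZK_c\le N_c+|Q_c|$, the same holds for the nuclei.

We discard piece $0$ and the matter of the overfull cells. The number $n_{\rm d}$ of discarded particles satisfies
\begin{equation}\label{l5}
\EE n_{\rm d}\le(C\theta+o(1))|\Omega| .
\end{equation}
Let $\gamma_c$ be the marginal of $\gamma'$ on the oscillators in $c$ and, unless $c$ is overfull, the matter in $c$. Let $\gamma_{\rm ext}$ be the marginal on the oscillators outside the cells. With $p$ running over the discarded pieces, strong subadditivity gives
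\[
S(\gamma')\le\sum_cS(\gamma_c)+S(\gamma_{\rm ext})+\sum_pS(p|{\rm f}).
\]
The exterior oscillators contribute a nonnegative term to $\cR_{h^\cC}$. Thus
\begin{equation}\label{l6}
\cR_{h^\cC}(\gamma')\ge\sum_c\cR_{h_c}(\gamma_c)-T\sum_pS(p|{\rm f}).
\end{equation}
By \eqref{s1} and \eqref{s2}, each discarded piece satisfies
\begin{equation}\label{l7}
\av{\cT(A)+V}_p-TS(p|{\rm f})\ge-2\eps\av{\fb}_p-C_\eps n_p .
\end{equation}
For piece $0$ we use this with $V$ omitted. The sum of the $\fb$ over all pieces is at most $C\fb_\Omega$.

Within distance $r$ of $\Omega$, the average of $d(y)$ over $u$ is at most $C/\ell$. Farther away, $d(y)\le C\dist(y,\Omega)^{-20}$. So $\EE d\le Cw/\ell$ everywhere, and \eqref{a3} gives
\begin{equation}\label{l8}
\EE\sum_yd(y)(1+\av{\cN_y})=o(1)|\Omega| .
\end{equation}
Let $\av\cdot_c'$ equal $\av\cdot_c$ if $c$ is not overfull, and zero otherwise. Combine Lemma \ref{decouple} with \eqref{l1}, \eqref{l2}, \eqref{l3} and \eqref{l5}--\eqref{l8}. The result is
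\begin{equation}\label{l9}
\EE\sum_c\big(\av{\cT(A)+V}_c'+\cR_{h_c}(\gamma_c)\big)
\le\cF(\sA,\gamma)+(C\eps+C_\eps\theta+o(1))|\Omega| .
\end{equation}

\medskip\noindent{\bf Step 5: the tiles.}
Let $\tau_c$ be the tile with field $\sB|_c$ and state $U_c^*\gamma_cU_c$. The dressing $U_c$ does not change $\av V$, $\bar\rho$, the entropy or the photon numbers. Each $\tau_c$ has at most $\ell^4$ particles.

The sum of the $\pi_c$ and their periodic images is at most $Cw$. Hence $\EE\sum_c\av{X_c}\le C_\s|\Omega|$. By Lemma \ref{dress} and \eqref{l2}, replacing $\cT(A)$ with $\cT(A_{\tau_c})$ in \eqref{l9} costs at most $o(1)|\Omega|$. Also $\sum_c\sE(\tau_c)\le\int w|\sB|^2$. With \eqref{a1} and \eqref{a2} we obtain
\[
\EE\sum_c\Phi(\tau_c)\le F+(C\s+C\eps+C_\eps\theta+o(1))|\Omega|,\qquad
\EE\sum_c\sE(\tau_c)\le C|\Omega| .
\]
By \eqref{l5} and the bound on $\sum_c|Q_c|$,
\[
\Big|\EE\sum_cK^+(\tau_c)-K\Big|\le(C\theta+o(1))|\Omega| .
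\]
Moreover $\EE\sum_c\Delta(\tau_c)=o(1)|\Omega|$. For the charge term this follows from \eqref{l4} and Jensen's inequality. For the photon term it follows from \eqref{a3} and \eqref{l8}. The other terms are $O(|\Omega|/\ell)$.

Choose $\eps$, then $\theta$, then $s$. Divide by $\EE|\cC|=(1+o(1))|\Omega|\ell^{-3}$, and recall that $|F|\le C|\Omega|$. We get a probability distribution on tiles whose means obey the four stated bounds. The mean of the vector $(\Phi,K^+,\sE,\Delta)\in\RR^4$ is a convex combination of finitely many of its values. This is the required mixture.
\qed

\subsection{Proof of Proposition \ref{fill}}
The mixture is fixed, and $i\to\infty$. We drop the index $i$. Divide space into {\it blocks} of $(J+4)^3$ cells. Each block has a core of $J^3$ cells, surrounded by two layers. By (VH), the number of blocks inside $\Omega$ is asymptotic to $|\Omega|/((J+4)\ell)^3$. Let $\cC$ be the family of their cells.

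An {\it auxiliary tile} has $\sfb=0$, and its state is the product of $\omega_{h_c}$ and a state from Lemma \ref{trial}. Then $\cR_{h_c}=0$, and $\av{\cN_y}$ and $\av{|A_\tau(x)|^2}$ are at most $C_\s$. Hence
\begin{equation}\label{aux}
\av{\cT(A_\tau)+V}\le Cn^{5/3}\ell^{-2}+C_\s n+CQ^2/\ell .
\end{equation}

\medskip\noindent{\bf Step 1: the block of a tile.}
Let $\tau$ be a tile of the mixture. Fill the core with the mirror images of $\tau$, so that the field in the core is $\sfb^\sharp$.

Let $\zeta$ be smooth with values in $[0,1]$, equal to $1$ on the core and to $0$ outside the first layer, with $|\nabla\zeta|\le C/\ell$. Give the block the potential $\zeta\sa$. The first layer has at most $CJ^2$ cells, so \eqref{per} gives
\begin{equation}\label{flux}
\int|\curl(\zeta\sa)|^2\le(J^3+CJ^2)\sE(\tau).
\end{equation}

The core has charge $J^3Q$. Neutralize it by an auxiliary tile in one cell of the second layer. This tile holds $J^3Q$ electrons if $Q\ge0$, and $J^3|Q|/Z$ nuclei if $Q<0$. We have $|Q|^{5/3}\ell^{-2}\le Q^2/\ell$ and $|Q|\le\ell+Q^2/\ell$. So by \eqref{Q} its energy \eqref{aux} is at most $C_{\s,J}\Delta(\tau)$.

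The other cells of the two layers hold no matter, and their oscillators are in the state $\omega_{h_c}$. The block is neutral and contains $J^3K^+(\tau)$ nuclei.

\medskip\noindent{\bf Step 2: the particle number.}
For each $a$, use a fraction $(1-2/J)t_a+o(1)$ of the blocks for the tile $\tau_a$. These blocks contain $(\lambda_J\overline{K^+}+o(1))|\Omega|$ nuclei. Note that
\[
\lambda_J(1+1/J)<1,\qquad\lambda_J(1-1/J)\ge1-15/J .
\]
So for large $i$ this number is less than $K$, and it falls short by at most $C|\Omega|/J$.

The unused blocks have total volume $(2/J+o(1))|\Omega|$. Put the missing nuclei and their electrons into the cells of these blocks, as neutral auxiliary tiles with $n\le C\ell^3$. By \eqref{aux}, their total energy is at most $C_\s|\Omega|/J$.

\medskip\noindent{\bf Step 3: the trial state.}
Let $\sA$ be the sum of the potentials $\zeta\sa$. It is supported in $\Omega$, so it defines an element of $H^1(\TT_L;\RR^3)$. In every cell that holds matter, $\sB$ coincides with the field of the tile there.

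Dress the state of each such tile by the operator $U_c$ of Lemma \ref{dress}. Take the product over all cells, and put the oscillators outside the cells in the thermal state of the exterior part of $h^\cC$. The particles of different cells have disjoint supports, so the product can be given the correct statistics without changing its entropy. Call the resulting state $\gamma$. It has exactly $K$ nuclei and $ZK$ electrons, and $\cR_{h^\cC}(\gamma)$ is the sum of the $\cR_{h_c}$ of the tiles.

There are three errors in comparing $\cF(\sA,\gamma)$ with the sum over the tiles.

First, we replace $h$ by $h^\cC$. Outside the cores, $\av{\cN_y}\le C_\s$. By Lemma \ref{decouple} and the definition of $\Delta$, the error is at most $C_\s\overline\Delta|\Omega|$ for large $i$.

Second, we apply Lemma \ref{dress}. Every cell holds at most $C_J\ell^4$ particles. The sum of the $\pi_c$ and their periodic images is bounded, and $\sum_y\pi_c(y)\le C\ell^3$. Hence
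\[
\sum_c\av{X_c}\le C\int_{\TT_L}|\sB|^2+C\sum_c\sum_{y\in c}\av{\cN_y}+C_\s|\Omega| .
\]
So this error is at most $C_{\s,\theta,J}\overline\Delta|\Omega|$, apart from a harmless factor $1+\ell^{-1}$ on the energies of the auxiliary tiles.

Third, there is the Coulomb energy between different cells. Since $\gamma$ is a product, it is the mutual energy of the mean charges $\bar\rho_c$. By Newton's theorem these may be replaced by $\eta*\bar\rho_c$, which is supported in $c$. Adding the nonnegative self-energies, we bound it by the Coulomb energy of $\tilde\rho=\sum_c\eta*\bar\rho_c$. The integral of $\tilde\rho$ over each block is zero. The Poincar\'e inequality on the blocks therefore gives
\[
\iint\frac{\tilde\rho(x)\tilde\rho(x')}{4\pi|x-x'|}\,dx\,dx'
=\sup_{v\in C_0^\infty}\Big(2\int\tilde\rho v-\int|\nabla v|^2\Big)
\le C(J\ell)^2\|\tilde\rho\|_2^2 .
\]
Neutral auxiliary tiles have $\bar\rho=0$. By Lemma \ref{trial} and \eqref{Q}, the block of $\tau$ contributes at most $C_J\Delta(\tau)$ to the right side.

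Adding these estimates and \eqref{flux}, we find
\[
\limsup_{i\to\infty}\frac1{|\Omega|}\Big(\cF(\sA,\gamma)+\frac12\int|\sB|^2\Big)
\le\lambda_J\overline\Phi+\frac CJ\overline\sE+\frac{C_\s}J+C_{\s,\theta,J}\overline\Delta .
\]
Lemma \ref{upper} completes the proof.
\qed

\subsection{Proof of Theorem \ref{main}}
Take two admissible sequences, of densities $\nu_1$ and $\nu_2$. Let $f_1$ and $f_2$ be the lower limits of $F/|\Omega|$ along them. They are finite by Lemma \ref{apriori}. Let $0\le t\le1$, and take a third admissible sequence, of density $\nu=t\nu_1+(1-t)\nu_2$. Let $f_3$ be the upper limit of $F/|\Omega|$ along it. We claim that
\begin{equation}\label{claim}
f_3\le tf_1+(1-t)f_2 .
\end{equation}

Fix $\s$, $J$ and $0<\delta\le\nu/J$. Apply Proposition \ref{cut} to the first two sequences with the same $\theta$, $\delta'$ and $s$. Use late members for which $F/|\Omega|$ is at most $f_1+\delta$ and $f_2+\delta$, respectively. More than half of the values of $\ell$ are good for each of them, so one value is good for both. Combine the two mixtures with weights $t$ and $1-t$. Proposition \ref{fill} gives
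\[
f_3\le\lambda_J\big(tf_1+(1-t)f_2+C\s+2\delta\big)+C\s+\frac{C_\s}J+C_{\s,\theta,J}\,\delta' .
\]
Let $\delta'\to0$, then $\delta\to0$, then $J\to\infty$, and finally $\s\to0$. This proves \eqref{claim}.

For $t=1$, \eqref{claim} says that the upper limit along any admissible sequence is at most the lower limit along any other of the same density. So the limit $f(\nu)$ exists and is independent of the sequence. For general $t$, \eqref{claim} says that $f$ is convex. A finite convex function on $(0,\infty)$ is continuous.
\qed

\appendix
\section{Stability with a local field energy}\label{appA}
We prove Lemma \ref{stab} from two published inequalities. We write $X_-$ for the negative part of $X$.

The first is the electrostatic inequality of Baxter \cite{bax80}, see also \cite[Chapter 5]{ls10}. If $R(x)$ is the distance from $x$ to the nearest nucleus, then
\begin{equation}\label{bax}
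\sum_{i<j}\frac{z_iz_j}{|x_i-x_j|}\ge-(2Z+1)\sum_{\rm electrons}\frac1{R(x_j)} .
\end{equation}
The second is due to Lieb, Solovej and Yngvason \cite{lsy94}. If $D_0^2$ is the Pauli operator on $\RR^3$ with a constant magnetic field $B_0$, and $W\ge0$, then
\begin{equation}\label{lsy}
\Tr(D_0^2-W)_-\le C|B_0|\int W^{3/2}+C\int W^{5/2}.
\end{equation}

Lieb--Thirring bounds for variable fields were developed in \cite{sob96,ffg97}. The following crude version suffices here.

\begin{lemma}\label{LT}
Let $D={\bf s}\cdot(p+eA)$, with Dirichlet conditions on $\cO$. For $W\ge0$ and $0<\eps\le1$,
\[
\Tr(\eps D^2-W)_-\le C\eps\fb_\cO+C_\eps\sum_{q^*\cap\cO\ne\emptyset}\Big[\Big(\int_{q^*}W^{3/2}\Big)^2+\int_{q^*}W^{5/2}\Big].
\]
\end{lemma}
\proof
Take a smooth quadratic partition of unity whose $q$-th function is supported in the cube of side $2$ concentric with $q$. Refine this function by a quadratic partition into cubes of side $2b_q^{-1/3}$. The small cubes lie in $q^*$ and have bounded overlap. The IMS error on each is at most $Cb_q^{2/3}$.

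On a small cube, the Poincar\'e gauge shows that $A$ is gauge equivalent to the potential of a constant field $B_0$, with $|B_0|\le b_q$, plus an error of size at most $Cb_q\cdot b_q^{-2/3}$. There we have $D^2\ge\frac12D_0^2-Cb_q^{2/3}$, after the gauge transformation.

Apply \eqref{lsy} to $2W/\eps+Cb_q^{2/3}$, restricted to the small cube. Summing over the small cubes that belong to $q$ gives at most
\[
C\eps(b_q^2+b_q^{5/3})+C_\eps\Big(b_q\int_{q^*}W^{3/2}+\int_{q^*}W^{5/2}\Big).
\]
Now use $C_\eps b_qI\le\eps b_q^2+C_\eps' I^2$ and sum over $q$.
\qed

\noindent{\it Proof of Lemma \ref{stab}:}
We first fix $A$, and we may assume $\eps\le1$.

The bound \eqref{bax} also holds for the Yukawa potential. Indeed, consider an isotropic Poisson process of planes, normalized so that a segment is hit by a mean number of planes equal to its length. Two points $x,x'$ lie in the same chamber with probability $e^{-|x-x'|}$. So $Y$ is the expectation of the sum of the Coulomb energies of the chambers. Apply \eqref{bax} in each chamber, where the distance to the nearest nucleus is at least $R(x)$.

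Thus $\max\{-V,-Y\}\le\sum_{\rm electrons}W(x_j)+CN$, with $W=CR^{-1}{\bf 1}_{\{R\le1\}}$. Let $K_q$ be the number of nuclei within distance $1$ of $q^*$. For $t\le1$, the set $\{R<t\}\cap q^*$ has volume at most $C\min\{1,K_qt^3\}$. Hence $\int_{q^*}W^p\le CK_q^{p/3}$ for $p=3/2$ and $p=5/2$. The sum over $q$ in Lemma \ref{LT} is then at most $CK$, and the Pauli principle gives \eqref{s1}.

With $\eps=1$ and $W=E$, Lemma \ref{LT} gives
\[
\Tr(D^2-E)_-\le C\fb_\cO+C(1+E^3)\#\cO .
\]
This implies \eqref{s3}. It also implies, for $t>0$,
\[
\Tr e^{-tD^2}=t^2\int_0^\infty e^{-tE}\Tr(D^2-E)_-\,dE\le C_t\fb_\cO .
\]
For a nucleus the same bound follows from the diamagnetic inequality.

Let $T>0$ and $\mu\ge1$. For either statistics, the logarithm of the grand partition function of $\frac12\cT(A)+\mu n$ is therefore at most $Ce^{-\beta\mu}\fb_\cO$. By the Gibbs variational principle, every state of the matter satisfies
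\[
TS\le\tfrac12\av{\cT(A)}+\mu n+Ce^{-\beta\mu}\fb_\cO .
\]
Choose $\mu$ large, apply this to the conditional states $\gamma_\xi$, and use \eqref{meas}. This proves \eqref{s2}.
\qed

\section{Energy comparison inequalities}\label{appB}
\noindent{\it Proof of Lemma \ref{field}:}
Let $\mathcal X$ be $\mathcal B$ or $\partial^a\curl\Ah$. Its components at different points commute.

Suppose that $T>0$. In the thermal state $\omega$, $\mathcal X$ is a centered Gaussian field. Let $\mathsf C$ be its covariance operator. The Gibbs variational principle and the Golden--Thompson inequality give, for $t\|\mathsf C\|<1$,
\begin{align*}
\frac t2\int w\av{|\mathcal X|^2}-\frac{\cR}{T}
&\le\log\Big\langle e^{\frac t2\int w|\mathcal X|^2}\Big\rangle_\omega\\
&=-\frac12\Tr\log(1-t\,w^{1/2}\mathsf Cw^{1/2})
\le\frac{t\Tr(w\mathsf C)}{2(1-t\|\mathsf C\|)} .
\end{align*}
For $\mathcal X=\mathcal B$, the nonzero eigenvalues of $\mathsf C$ are $\frac{|k|}2\coth\frac{\beta|k|}2$ with $0<|k|\le2\s$. For small $\s$ they are at most $T(1+\s/2)$, and $\Tr(w\mathsf C)\le C\s^3\int w$. The choice $t=\beta(1-\s)$ gives \eqref{f1}.

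For the hard field, $\mathsf C$ is a multiplier supported in $|k|\le1$ and bounded independently of $\s$. A small fixed $t$ gives \eqref{f2}.

Suppose that $T=0$. We argue as in \cite{bfg96}. Write $\mathcal X=\mathcal X^++(\mathcal X^+)^*$, where $\mathcal X^+$ is the annihilation part. Then
\[
|\mathcal X(x)|^2\le4\,\mathcal X^+(x)^*\cdot\mathcal X^+(x)+2\av{|\mathcal X(x)|^2}_{\rm vacuum}.
\]
For $\mathcal B$, the integral of $(\mathcal X^+)^*\cdot\mathcal X^+$ over $\TT_L$ is $H_{\rm s}/2$, and the vacuum term is at most $C\s^4$. For the hard field the integral is at most $C\dG(h)$, and the vacuum term is at most $C$. This gives \eqref{f1} and \eqref{f2}.

Finally put $h'=h-\frac\s4w$, so that $h'\ge\s/4$. We have $\cR_{h'}(\gamma_{\rm f})\ge0$. As in Lemma \ref{decouple}, the free energies of $h$ and $h'$ differ by at most $C_\s\sum_yw(y)$. This gives \eqref{f3} for all $T\ge0$.
\qed

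\noindent{\it Proof of Lemma \ref{lower}:}
Let $\tilde\gamma$ be a state of the matter and both fields, with marginal $\gamma_{\rm s}$ on the soft field. Use the Schr\"odinger representation of the soft field, in which $\mathcal A$ is multiplication by a trigonometric polynomial $\sA$. Let $P$ be the law of $\sA$, and let $\gamma_\sA$ be the conditional state of the matter and the hard field.

The operator $\cT(g*\mathcal A+\Ah)+V+\dG(h)$ is diagonal in $\sA$. By \eqref{meas}, the Gibbs functional of $\tilde\gamma$ is at least
\[
\int\cF(\sA,\gamma_\sA)\,dP(\sA)+\cR_{|k|}(\gamma_{\rm s}).
\]
By \eqref{f1}, this is at least
\[
\int\Big(\cF(\sA,\gamma_\sA)+\frac{1-\s}2\int w|\sB|^2\Big)dP(\sA)-C\s^2\int w .
\]
The integral is not smaller than the infimum in the lemma. Minimizing over $\tilde\gamma$ completes the proof.
\qed

\end{document}
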